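\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}

\title{The number of moduli of varieties of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how many moduli a variety of general type can have in terms of its volume. In each dimension we show that the number of moduli of a stable pair with coefficients in a fixed DCC set is at most a constant times its volume. For surfaces we find the optimal bound: a minimal surface of general type with $K^2\ge 50000$ has at most $\frac72K^2+28$ moduli. This value is attained for every even $K^2$ in that range, and only on the Noether line.
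\end{abstract}

\maketitle
\tableofcontents

\section{\bf Introduction}

The ground field is $\C$. A curve of genus $g\ge 2$ depends on $3g-3=\frac32\deg K$ moduli. In higher dimension the degree of $K$ is replaced by the volume, and varieties of general type with given dimension and volume again have a moduli space \cite{Gi}\cite{Ko3}. There is no longer a formula for the dimension of this space, since deformations can be obstructed and different components can have different dimensions. For a minimal surface $S$ of general type, deformation theory gives
$$
10\chi(\OO_S)-2K_S^2\le M(S)\le h^1(T_S),
$$
where the \emph{number of moduli} $M(S)$ is the dimension of the moduli space at $S$. The problem of bounding $M(S)$ from above by numerical invariants goes back to Castelnuovo and was taken up by Catanese \cite{Ca}. In this paper we determine the order of growth of the number of moduli in every dimension, and the optimal linear bound for surfaces of large volume.\\

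\textbf{\textsf{The optimal bound for surfaces.}}
Our main result says that Horikawa's surfaces \cite{Ho} have the largest number of moduli.

\begin{thm}\label{t-sharp}
Let $S$ be a minimal surface of general type with $K_S^2\ge 50000$. Then
$$
M(S)\le \frac72K_S^2+28,
$$
and equality implies $K_S^2=2\chi(\OO_S)-6$. For each even number $k\ge 50000$, equality holds for some $S$ with $K_S^2=k$.
\end{thm}

Catanese \cite{Ca} proved $M(S)\le 10\chi(\OO_S)+3K_S^2+108$ in general, and $M(S)\le 10\chi(\OO_S)+q(S)+1$ when $|K_S|$ contains a smooth curve. With Noether's inequality these give the slopes $8$ and $5$ in terms of $K_S^2$, and we know of no later improvement of the general slope. Bounds for irregular surfaces under additional assumptions are given in \cite{Ca}\cite{Re2}.

Some restriction on $K_S^2$ is necessary: the double planes branched in degrees $8$ and $10$ have $\frac72K_S^2+29$ moduli. The number $50000$ is far from optimal. We do not determine the maximum of $M(S)$ below it, nor the exact maximum for odd $K_S^2$.\\

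\textbf{\textsf{Surfaces without a fibration of genus two.}}
The slope drops once fibrations of genus two are excluded.

\begin{thm}\label{t-gap}
Let $\mathcal M$ be an irreducible component of the moduli space of minimal surfaces of general type with $K^2\ge 50000$. If the general member of $\mathcal M$ has no fibration of genus two, then
$$
\dim\mathcal M\le \frac{10K^2+112}{3}.
$$
\end{thm}

\textbf{\textsf{First order deformations.}}
The proofs rest on the next estimate, which also covers obstructed deformations and small volumes.

\begin{thm}\label{t-tangent}
Let $S$ be a minimal surface of general type with $K_S^2\ge 5$. Then
$$
h^1(T_S)\le 10\chi(\OO_S)+K_S^2+2.
$$
Assume moreover that the canonical map is generically finite, and let $h$ be the product of its degree and the degree of its image. Then
$$
h^1(T_S)\le 10\chi(\OO_S)+2(K_S^2-h)+4.
$$
\end{thm}

\textbf{\textsf{Linear growth in every dimension.}}
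A \emph{stable pair} $(X,B)$ is a projective semi-log canonical pair with $K_X+B$ ample. Its volume is $(K_X+B)^{\dim X}$. A family has \emph{maximal variation} if each isomorphism class occurs over at most countably many points of the base.

\begin{thm}\label{t-linear}
Let $d$ be a natural number and $\Phi\subset[0,1]$ a DCC set of rational numbers. Then there is a number $c$, depending only on $d$ and $\Phi$, with the following property. Consider a family of stable pairs over a smooth variety $T$ such that
\begin{itemize}
\item the fibres have dimension $d$ and volume $v$,
\item the coefficients of their boundaries belong to $\Phi$, and
\item the family has maximal variation.
\end{itemize}
Then $\dim T\le cv$.
\end{thm}

In particular, a canonical model of dimension $d$ and volume $v$ has at most $cv$ moduli. The products $F\times C$, with $F$ fixed and $C$ a curve of large genus, show that linear growth occurs. Four points on $\PP^1$ with coefficients slightly larger than $\frac12$ show that the DCC condition cannot be dropped.

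Effective birationality \cite{HMX2} makes the components of the fibres birational to hypersurfaces of degree $O(v)$, and counting the coefficients of their equations gives a bound of order $v^{d+1}$. We are not aware of an earlier linear bound for canonical models of dimension at least three, or for stable surfaces. Note that no bounded multiple of $K_X+B$ need be Cartier.\\

\textbf{\textsf{Structure of the paper.}}
Section 2 contains conventions, quoted results and two lemmas. In Section 3 we count the moduli of normal stable pairs. In Section 4 we prove Theorem \ref{t-tangent}, and show that a surface with many first order deformations has a fibration of bounded genus (\ref{p-trichotomy}). In Section 5 we count the moduli of fibred surfaces (\ref{l-fibred}, \ref{p-hyperelliptic}). Theorems \ref{t-sharp}, \ref{t-gap} and \ref{t-linear} are proved in Section 6.\\

\textbf{\textsf{Sketch of some proofs.}}
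Theorem \ref{t-linear} and the fibred case of Theorem \ref{t-sharp} are proved in the same way. We pass to a birational model on which all the moduli are carried by hypersurfaces in a simple ambient variety. These hypersurfaces are very singular. Their motions inject into a space of adjoint forms on a resolution, and the dimension of this space is controlled by the volume.

For a surface we have $h^1(T_S)=10\chi(\OO_S)-2K_S^2+h^0(\Omega_S(K_S))$. As in \cite{Ca}, we estimate the last term by restricting to pluricanonical curves. A Grauert--M\"ulich argument limits the instability of $\Omega_S$ on these curves, which allows us to apply Clifford's theorem even if $|K_S|$ has fixed components and base points. This gives the slope $\frac{10}3$ unless the canonical map is composed with a pencil or is a double cover of a surface of small degree. In the remaining cases there is a fibration of bounded genus, and the essential case is the hyperelliptic one. There we compare two effects of a singularity of the branch curve: it lowers the volume, and it lowers the number of moduli. In genus two the second effect is the stronger one, so the extremal branch curves are smooth.

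\section{\bf Preliminaries}

For a minimal surface $S$ of general type we write $k=K_S^2$ and $\chi=\chi(\OO_S)$. A \emph{fibration} of $S$ is a morphism with connected fibres onto a smooth curve. Its \emph{genus} is the genus of a general fibre, which is at least two. It is \emph{hyperelliptic} if a general fibre is hyperelliptic.

\subsection{Families}\label{ss-families}
A family of stable pairs over a smooth variety $T$ is a flat projective morphism $(\mathcal X,\mathcal B)\to T$ with stable fibres such that $K_{\mathcal X/T}+\mathcal B$ is $\Q$-Cartier. Replacing $T$ by a smooth variety which is quasi-finite and dominant over it preserves both $\dim T$ and maximal variation.

The geometric generic fibre is defined over a field isomorphic to $\C$. We make constructions on this fibre and then \emph{spread them out}: after replacing $T$ as above, they extend over $T$ with constant numerical invariants. We also use repeatedly that if a holomorphic map on $T$ has countable fibres, then its generic rank is $\dim T$.

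Each irreducible component $\mathcal M$ of the moduli space of surfaces of general type is dominated by a smooth family of minimal surfaces of maximal variation with $\dim T=\dim\mathcal M$. Mapping $T$ locally to Kuranishi spaces shows that $\dim T\le h^1(T_S)$ for every fibre $S$, hence also for the geometric generic fibre.

\subsection{Variation of hypersurfaces}
The next lemma is a form of the classical argument with the characteristic series. For curves see \cite{AC}.

\begin{lem}\label{l-characteristic}
Let $P$ be a smooth projective variety of dimension $e+1$. Let $V\to T$ be a smooth proper morphism of complex manifolds with connected fibres of dimension $e$, and $\psi\colon V\to P$ a holomorphic map. Assume that the reduced images $Y_t=\psi(V_t)$ form a flat family of divisors. Then the rank at $t$ of the induced map from $T$ to the Hilbert scheme of $P$ is at most $h^0(K_{V_t}-\psi_t^*K_P)$.
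\end{lem}
\begin{proof}
Let $u$ be a tangent vector of $T$ at $t$, and lift it locally to a vector field $\tilde u$ along $V_t$. The rule
$$
w_1\wedge\dots\wedge w_e\mapsto \psi_*w_1\wedge\dots\wedge\psi_*w_e\wedge\psi_*\tilde u
$$
does not depend on the lift. It defines a section $s_u$ of $K_{V_t}-\psi_t^*K_P$, linear in $u$.

Suppose $s_u=0$. At a general point of $V_t$ the image of $d\psi_t$ is the tangent space of $Y_t$, so $\psi_*\tilde u$ is tangent to $Y_t$. Let $F(z,t)$ be a local equation of the family of divisors. Differentiating $F(\psi_t(x),t)=0$ along $\tilde u$ shows that $\partial_uF$ vanishes at the general points of $Y_t$, hence on $Y_t$. Thus $u$ is in the kernel of the differential of the map to the Hilbert scheme.
\end{proof}

If each $\psi_t$ is generically finite onto its image, then the flatness assumption holds after shrinking $T$.

\subsection{Effective birationality}\label{ss-eff-bir}
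Let $d$ be a natural number and $\Phi\subset[0,1]$ a DCC set. By \cite[Theorem 1.3]{HMX2}, there is a natural number $m$ such that $|\lfloor m(K_X+B)\rfloor|$ defines a birational map for every projective lc pair $(X,B)$ of dimension $d$ with coefficients in $\Phi$ and $K_X+B$ big.

\subsection{Surfaces}\label{ss-surfaces}
Let $S$ be a minimal surface of general type and $S'$ a smooth projective surface birational to it. We use the following results.
\begin{enumerate}
\item $k\le 9\chi$ \cite[Chapter VII]{BHPV}. If $k\ge 5$, then $|2K_S|$ is base point free \cite{Re1}.
\item If $N\subset\Omega_{S'}$ is an invertible subsheaf, then $N$ is not big \cite{Bo}, and $N\cdot H\le K_{S'}\cdot H$ for every nef divisor $H$. The latter is generic semipositivity \cite{Mi}, extended from ample to nef divisors by continuity.
\item If $N\subset\Omega_S$ is an invertible subsheaf, then $N\cdot K_S\le k/2$. This is the semistability of $\Omega_S$ with respect to $K_S$ \cite{En}\cite{Ts}.
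\item Let $Y$ be a smooth projective surface, $A$ a nef divisor, and $D$ a smooth curve with $K_Y\cdot D<0$. Through each point of $D$ there is a rational curve of $A$-degree at most $4(A\cdot D)/(-K_Y\cdot D)$ \cite{MM}\cite[II.5.8]{Ko1}.
\item Fix $g\ge 2$, a smooth projective curve, and a finite subset of it. There are only finitely many non-isotrivial relatively minimal fibrations of genus $g$ over the curve which are smooth outside the subset \cite{Ar}.
\end{enumerate}
Since $h^0(T_S)=0$, Riemann--Roch and Serre duality give
\begin{equation}\label{e-rr}
h^1(T_S)=10\chi-2k+h^0(\Omega_S(K_S)).
\end{equation}
Note also that $p_g(S)\ge\chi-1$. Finally, for nef divisors $H,D_1,D_2$ on a surface the Hodge index theorem gives
\begin{equation}\label{e-hodge}
H^2\,(D_1\cdot D_2)\le 2(H\cdot D_1)(H\cdot D_2).
\end{equation}

\subsection{Rank two bundles on curves}
We need Clifford's inequality for bundles which may be unstable.

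\begin{lem}\label{l-clifford}
Let $C$ be a smooth projective curve of genus $g\ge 2$, and $E$ a bundle of rank two and degree $e$ with $0\le e\le 4g-4$. Assume that every line subbundle of $E$ has degree at most $a$, where $a\le e$. Then
$$
h^0(E)\le \frac e2+2+\frac12\max\{0,\,a-(2g-2)\}.
$$
\end{lem}
\begin{proof}
If $E$ is semistable, then $h^0(E)\le\frac e2+2$ by Clifford's theorem for semistable bundles of slope in $[0,2g-2]$ \cite[Theorem 2.1]{BGN}. Otherwise $E$ has a line subbundle of degree in $(\frac e2,a]$, and the quotient has degree in $[0,2g-2]$. By Clifford's theorem and Riemann--Roch, a line bundle of degree $j\ge0$ has at most $\frac j2+1+\frac12\max\{0,j-(2g-2)\}$ independent sections. Apply this to the subbundle and the quotient.
\end{proof}

\section{\bf Moduli of normal stable pairs}

In this section we treat the normal case of Theorem \ref{t-linear}, in a form which can be summed over irreducible components. The volume comparison in Step 2 follows \cite{HMX1} and \cite[Proposition 4.4]{Bi}. The reduction to lc places in Step 4 is the idea used in \cite[Section 5]{HMX1}.

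\begin{prop}\label{p-normal}
Let $d$ and $\Phi$ be as in Theorem \ref{t-linear}. There is $c$, depending only on $d$ and $\Phi$, with the following property. Consider a family over $T$ of normal irreducible stable pairs of dimension $d$ and volume $v$ with coefficients in $\Phi$. After replacing $T$ as in \ref{ss-families}, there is a morphism $T\to U$ such that $\dim U\le cv$ and only countably many isomorphism classes of pairs occur over each fibre of $T\to U$.
\end{prop}
\begin{proof}
The morphism will record a hypersurface birational to the given variety, together with the image of the boundary.\\

\emph{Step 1.} We begin by constructing the hypersurface. We can assume $1\in\Phi$. Let $\epsilon$ be the least positive element of $\Phi$, let $m$ be as in \ref{ss-eff-bir}, and let $(X,B)$ be the geometric generic fibre. Take a log resolution $W\to X$ of the pair on which the map given by $|\lfloor m(K_X+B)\rfloor|$ becomes a morphism, and let $H$ be the pullback of a hyperplane. Let $\Gamma$ be the birational transform of $B$ plus the reduced exceptional divisor, and put $G=\lceil\Gamma\rceil$. Since $(X,B)$ is lc, $\vol(K_W+\Gamma)=v$ and $m(K_W+\Gamma)-H$ is pseudo-effective. In particular $m^dv\ge H^d\ge1$.

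A general choice of $d+2$ sections of $H$ gives a birational morphism $\phi$ from $W$ onto a hypersurface $Y\subset\PP^{d+1}$, possibly a hyperplane. Projection from a point of $\PP^{d+1}(\C)$ outside $Y$ gives a finite morphism $Y\to\PP^d$. Let $\psi\colon W\to\PP^d$ be the composition. Its ramification divisor belongs to $|K_W+(d+1)H|$. Let $D_1,\dots,D_r$ be the components of $G$ which are not contracted by $\psi$, and put $Q_i=\psi(D_i)$.\\

\emph{Step 2.} Next we bound the number of sections of $L=K_W+G+(d+2)H$. We have $G\le\frac1\epsilon\Gamma$ and
$$
\Gamma=(K_W+\Gamma)+(d+1)H-(K_W+(d+1)H).
$$
Thus $a(K_W+\Gamma)-L$ is pseudo-effective, where
$$
a=1+\frac{1+(d+1)m}{\epsilon}+(d+2)m,
$$
and so $\vol(L)\le a^dv$. Since $|L-H|$ is not empty, $|L|$ defines a birational map. Its image is non-degenerate, so has degree at least $h^0(L)-d$. Therefore
$$
h^0(L)\le\vol(L)+d\le(a^d+dm^d)v.
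$$

\emph{Step 3.} We now define $T\to U$. Spread out the construction, send $t$ to $(Y_t,Q_{1,t},\dots,Q_{r,t})$, and let $U$ be the closure of the image. By Lemma \ref{l-characteristic},
$$
\dim U\le h^0(K_W+(d+2)H)+\sum_i h^0(K_{D_i}+(d+1)H|_{D_i}).
$$
The first term is at most $h^0(L)$. For $D=\sum D_i$ we have an injection $\bigoplus\omega_{D_i}\to\omega_D$. Moreover $h^1(K_W+(d+1)H)=0$ by Kawamata--Viehweg vanishing, so every section of $\omega_D((d+1)H)$ lifts to $K_W+D+(d+1)H$. Hence the sum is also at most $h^0(L)$. We get $\dim U\le cv$ with $c=2(a^d+dm^d)$.\\

\emph{Step 4.} It remains to show that $(Y,Q_1,\dots,Q_r)$ determines a closed fibre $(X,B)$ up to countably many possibilities. Fix a resolution $Z\to Y$ and a simple normal crossing divisor $\Sigma$ containing the exceptional divisors and the inverse images of the $Q_i$. Identify the function fields of $X$, $W$ and $Z$ using $\phi$. For a prime divisor $E$ over $Z$, let $b_E$ be its coefficient in $B$ if $E$ is a divisor on $X$, and let $b_E=1$ otherwise. As $(X,B)$ is lc, $H^0(\lfloor l(K_X+B)\rfloor)$ is the space of rational $l$-canonical forms $s$ such that
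\begin{equation}\label{e-conditions}
\ord_E(s)\ge -lb_E
\end{equation}
for all $E$. These spaces determine $(X,B)$ because $K_X+B$ is ample.

A prime divisor $E$ on $Z$ which is not in $\Sigma$ appears on $W$ and is not a component of $G$, so $b_E=0$. Thus a form satisfying \eqref{e-conditions} for the divisors on $Z$ is a section of $l(K_Z+\Sigma)$. It then satisfies $\ord_E(s)\ge l(a(E,Z,\Sigma)-1)$ for every $E$, where the log discrepancy $a(E,Z,\Sigma)$ is a non-negative integer. This implies \eqref{e-conditions} unless $E$ is both an lc place of $(Z,\Sigma)$ and a divisor on $X$. There are finitely many such $E$.

So $(X,B)$ is determined by finitely many lc places of $(Z,\Sigma)$, including the components of $\Sigma$, and a rational number for each of them. The lc places of $(Z,\Sigma)$ form a countable set, and the claim follows.
\end{proof}

\section{\bf First order deformations of surfaces}

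In this section $S$ is a minimal surface of general type.

\subsection{The cotangent bundle on a moving curve}
We adapt the proof of the Grauert--M\"ulich theorem \cite[Section 3.1]{HL}.

\begin{lem}\label{l-gm}
Let $\sigma\colon S'\to S$ be a birational morphism from a smooth projective surface, and let $|H|$ be a base point free linear system on $S'$ with $H^2>0$. If $C\in|H|$ is general, then every line subbundle of $\sigma^*\Omega_S|_C$ has degree at most
$$
\max\Big\{K_{S'}\cdot H,\ \frac{\sigma^*K_S\cdot H+H^2}{2}\Big\}.
$$
\end{lem}
\begin{proof}
Put $E=\sigma^*\Omega_S$. We can assume that for general $C$ the bundle $E|_C$ has a line subbundle $L_1$, with quotient $L_2$, such that $\deg L_1-\deg L_2>H^2$. Then $L_1$ is the unique line subbundle of maximal degree. Let $\mathcal C\subset S'\times|H|$ be the universal curve and $p\colon\mathcal C\to S'$ the projection, which is a projective bundle. Over a non-empty open subset of $|H|$, the $L_1$ form a line subbundle $\mathcal L\subset p^*E$. Differentiating $\mathcal L$ along the fibres of $p$ gives a homomorphism
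$$
T_{\mathcal C/S'}\to\mathcal L^{-1}\otimes(p^*E/\mathcal L).
$$

If $C$ is defined by $s\in H^0(H)$, then $T_{\mathcal C/S'}|_C$ is the kernel of the surjection $(H^0(H)/\C s)\otimes\OO_C\to\OO_C(H)$. It has degree $-H^2$ and its subsheaves have non-positive degree, so its invertible quotients have degree at least $-H^2$. Therefore the homomorphism vanishes on $C$.

It follows that $\mathcal L$ is constant along the fibres of $p$, so it comes generically from a saturated invertible subsheaf $N\subset E$. A general $C$ avoids the finitely many points where $N$ is not a subbundle, hence $L_1=N|_C$. Since $N\subset E\subset\Omega_{S'}$, we have $N\cdot H\le K_{S'}\cdot H$ by \ref{ss-surfaces}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-tangent}]
By \eqref{e-rr}, the task is to estimate $h^0(\Omega_S(K_S))$.\\

\emph{Step 1.} We first use a general curve $C\in|2K_S|$. It is smooth and connected with $2g(C)-2=6k$. By Lemma \ref{l-gm}, line subbundles of $\Omega_S|_C$ have degree at most $3k$. Thus Lemma \ref{l-clifford} applies to $\Omega_S(K_S)|_C$ with $e=6k$ and $a=5k$. As $\Omega_S(-K_S)\simeq T_S$ has no sections, we get $h^0(\Omega_S(K_S))\le 3k+2$. This gives the first inequality. It also gives the second one if $k\ge 2h$, so from now on we assume $k<2h$.\\

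\emph{Step 2.} Here we set up the canonical curve. Let $H_0$ be the movable part of $|K_S|$. Let $\sigma\colon S'\to S$ be obtained by successively blowing up its base points, which have multiplicities $m_i\ge1$, and let $|H|$ be the resulting base point free system. Then $H^2=h$. Put
$$
K=\sigma^*K_S,\qquad x=K\cdot H,\qquad \beta=(K_{S'}-K)\cdot H=\sum m_i.
$$
Since $K_S$ and $H_0$ are nef and $K_S-H_0$ is effective, $H_0^2\le x\le k$. Moreover $\beta\le\sum m_i^2=H_0^2-h$. Hence
$$
0\le\beta\le x-h,\qquad x\le k<2h.
$$
A general $C\in|H|$ has $2g(C)-2=x+\beta+h$. Put $E=\sigma^*\Omega_S$. By Lemma \ref{l-gm}, line subbundles of $E|_C$ have degree at most $x+\beta$.\\

\emph{Step 3.} We claim that $E(K-2H)$ has no non-zero section. Such a section would give injections $\OO_S(2H_0-K_S)\to\Omega_S$ and $\OO_{S'}(2H-K)\to\Omega_{S'}$. By \ref{ss-surfaces}(3), the first one implies $x\le\frac34k$. Then
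$$
(2H-K)^2=4h-4x+k\ge 4h-2k>0,\qquad (2H-K)\cdot H=2h-x>0.
$$
So $2H-K$ is big, which contradicts \ref{ss-surfaces}(2).\\

\emph{Step 4.} Finally we restrict to $C$ twice. By Step 3,
$$
h^0(\Omega_S(K_S))\le h^0(E(K)|_C)+h^0(E(K-H)|_C).
$$
We apply Lemma \ref{l-clifford} to both terms; its assumptions follow from the inequalities of Step 2. For the first bundle $e=3x$ and $a=2x+\beta$, so $a-(2g(C)-2)=x-h$. For the second one $e=3x-2h$ and $a=2x+\beta-h$, so $a-(2g(C)-2)=x-2h<0$. Therefore
$$
h^0(\Omega_S(K_S))\le\Big(2x-\frac h2+2\Big)+\Big(\frac{3x}2-h+2\Big)\le\frac72k-\frac32h+4.
$$
Thus $h^1(T_S)\le10\chi+\frac32(k-h)+4$. This implies the second inequality because $h\le k$.
\end{proof}

\subsection{Fibrations of bounded genus}
The next statement is proved by the usual analysis of the canonical map; compare \cite{Be}\cite{Xi}.

\begin{prop}\label{p-trichotomy}
If $k\ge 50000$, then at least one of the following holds:
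\begin{enumerate}
\item $h^1(T_S)\le\frac13(10k+112)$;
\item $k\ge4\chi-8$, and $S$ has a fibration of genus at most $5$;
\item $S$ has a hyperelliptic fibration of genus at most $109$.
\end{enumerate}
\end{prop}
\begin{proof}
Note that $\chi\ge k/9>5000$. We use the following observation twice. Suppose that irreducible curves $F$ with $K_S\cdot F\le216$ form a covering family of $S$. Then $0\le F^2\le216^2/k<1$ by the Hodge index theorem. So distinct members are disjoint, and they are fibres of a fibration of genus $1+\frac12K_S\cdot F$.\\

\emph{Step 1.} Suppose first that $|K_S|$ is composed with a pencil, with general irreducible member $F$. The movable part is numerically equivalent to $aF$ with $a\ge p_g-1\ge\chi-2$. Hence
$$
9\chi\ge k\ge(\chi-2)\,K_S\cdot F.
$$
So $K_S\cdot F\le9$, and we get a fibration of genus $g\le5$. If $g=2$, then (3) holds. If $g\ge3$, then $K_S\cdot F\ge4$ and (2) holds.\\

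\emph{Step 2.} From now on the canonical map is generically finite, and we use $S'$, $K$, $H$, $C$ and $h$ as in Step 2 of the previous proof. If $h\ge3\chi-10$, then Theorem \ref{t-tangent} gives
$$
h^1(T_S)\le\frac{10}3(h+10)+2(k-h)+4\le\frac{10k+112}3.
$$
So we can assume $h<3\chi-10\le3p_g-7$.

We show that the canonical map has degree two. Its image has degree at least $p_g-2$, so the degree of the map is less than three. Suppose that it is birational. We recall Castelnuovo's argument. Put $r=p_g-2$. Both $H|_C$ and $2H|_C$ are special, so $h\ge2r$ and $h^0(2H|_C)\le h+1$ by Clifford's theorem. A general hyperplane section of the image of $C$ consists of $h$ points in linearly general position in $\PP^{r-1}$, and these impose at least $2r-1$ conditions on quadrics. Thus $h^0(2H|_C)\ge3r$. This gives $h\ge3p_g-7$, a contradiction.\\

\emph{Step 3.} Next we find rational curves of small degree on the canonical image. Let $Y$ be a resolution of the image and $A$ the pullback of a hyperplane. Then
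$$
\chi-3\le A^2=\frac h2<\frac32\chi-5.
$$
A general $D\in|A|$ has $h^0(A|_D)\ge\chi-2>\frac12A^2+1$, so $A|_D$ is non-special. Hence $g(D)\le A^2+3-\chi$, and
$$
-K_Y\cdot A=A^2+2-2g(D)\ge2\chi-4-A^2>\frac13A^2.
$$
By \ref{ss-surfaces}(4), a general point of $Y$ lies on a rational curve of $A$-degree at most $12$.\\

\emph{Step 4.} Taking inverse images, we find through a very general point of $S'$ an irreducible curve $F$ which maps with degree at most two onto a rational curve and has $H\cdot F\le24$. It belongs to a covering family, so it is nef. By \eqref{e-hodge},
$$
K\cdot F\le\frac{48\,K\cdot H}{h}\le\frac{48\cdot9\chi}{2\chi-6}<217.
$$
By the observation above, the image of $F$ on $S$ is a fibre of a fibration of genus at most $109$. Since $S$ has only countably many fibrations and the point is very general, it is a very general fibre. Thus the fibration is hyperelliptic.
\end{proof}

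\section{\bf Moduli of fibred surfaces}

In this section we fix a smooth family of minimal surfaces of general type of maximal variation over a smooth variety $T$. We assume that its geometric generic fibre $S$ has a fibration $S\to B$ of genus $g$ over a curve of genus $b$.

\subsection{Counting singular fibres}
For an arbitrary fibration a rough estimate is enough.

\begin{lem}\label{l-fibred}
We have $\dim T\le12\chi-k+7(g-1)$.
\end{lem}
\begin{proof}
Spread out the fibration, and let $s$ be the number of singular fibres. As $g\ge2$, each singular fibre has larger topological Euler characteristic than a smooth fibre \cite[III.11]{BHPV}. So Noether's formula gives
$$
s\le12\chi-k-4(g-1)(b-1).
$$
The base curve together with the critical values depends on at most $3b+s$ parameters. In the non-isotrivial case these data determine the surface up to finitely many choices, by \ref{ss-surfaces}(5). In the isotrivial case we also record the general fibre, which depends on at most $3g-3$ parameters. The surface is then determined by the monodromy in the finite automorphism group of the fibre, so again there are finitely many choices. Thus $\dim T\le3b+s+3g-3$, and the lemma follows because $4(g-1)>3$.
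\end{proof}

\subsection{Hyperelliptic fibrations}
We use the description by double covers of ruled surfaces, as in \cite{Ho}\cite{Xi}.

\begin{prop}\label{p-hyperelliptic}
Assume that $S\to B$ is hyperelliptic.
\begin{enumerate}
\item If $g\ge3$, then $\dim T\le\frac52k+22g-24$.
\item If $g=2$, then $\dim T\le\frac72k+28$, and equality implies $k=2\chi-6$.
\end{enumerate}
\end{prop}
\begin{proof}
We attach two numbers $n$ and $\delta$ to the branch curve. In terms of them we bound $k$ from below and $\dim T$ from above, and then we compare the bounds.\\

\emph{Step 1.} We start by choosing the branch curve. The surface $S$ is birational over $B$ to a double cover of a $\PP^1$-bundle $P\to B$, branched along a reduced divisor $R$ which is divisible by two in $\Pic(P)$. Let $F$ be a fibre of $P\to B$ and write
$$
R\equiv-(g+1)K_{P/B}+nF
$$
with $n$ an integer. Since $K_{P/B}^2=0$ and $K_{P/B}\cdot F=-2$, we have
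\begin{equation}\label{e-numbers}
R^2=4(g+1)n,\qquad K_P\cdot R=-2n+4(g+1)(b-1).
\end{equation}
Let $\delta$ be the sum of the delta invariants of the singular points of $R$. If $g_C$ denotes the geometric genus of a component $C$ of $R$, then
\begin{equation}\label{e-delta}
\sum_C(g_C-1)=\frac12R\cdot(R+K_P)-\delta.
\end{equation}

Suppose $R$ contains $w$ fibres. Apply these formulas to the horizontal part of $R$, and use $g_C-1\ge(C\cdot F)(b-1)$. We find that its delta invariant is at most $(2g+1)(n-w)$. In particular $n\ge w\ge0$. Each fibre adds $2g+2$ to the delta invariant, so
\begin{equation}\label{e-range}
0\le\delta\le(2g+2)n.
\end{equation}

Choose $(P,R)$ with $n$ minimal. Let $p$ be a point where $R$ has multiplicity $2m$ or $2m+1$. On the blow-up of $p$, the branch divisor has degree $2m$ on the exceptional curve and degree $2(g+1-m)$ on the birational transform of the fibre. So the elementary transformation at $p$ changes $R^2$ by $4(g+1-m)^2-4m^2$, that is, it changes $n$ by $g+1-2m$. By minimality $2m\le g+1$. Thus all multiplicities of $R$ are at most $g+2$, and they are at most $3$ if $g=2$.\\

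\emph{Step 2.} Next we bound $k$ from below. Let $P'\to P$ be obtained by successively blowing up the points where the birational transform of $R$ has multiplicity $s_j\ge3$, until it becomes a curve $R'$ with multiplicities at most two. Then $(P',\frac12R')$ has canonical singularities. Put $D=K_{P'}+\frac12R'$.

On a suitable smooth model $P''\to P'$ the branch divisor $R''$ is smooth, and it contains the birational transform of $R'$. Hence $K_{P''}+\frac12R''$ is at least the pullback of $D$. Its own pullback to the double cover is a canonical divisor. Therefore
$$
k=2\vol(K_{P''}+\tfrac12R'')\ge2\vol(D)\ge2D^2,
$$
where the last inequality follows from Riemann--Roch as $D\cdot F=g-1>0$. By \eqref{e-numbers},
$$
2D^2=2(g-1)n+8(g-1)(b-1)-\frac12\sum(s_j-2)^2.
$$
Now $\delta\ge\frac12\sum s_j(s_j-1)$, and $\frac{(s-2)^2}{s(s-1)}$ increases with $s\ge2$. So the multiplicity bounds of Step 1 give
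\begin{equation}\label{e-volume}
k-8(g-1)(b-1)\ge2(g-1)n-\gamma\delta,
\end{equation}
where $\gamma=\frac16$ if $g=2$, and $\gamma=\frac{g^2}{(g+1)(g+2)}$ if $g\ge3$.\\

\emph{Step 3.} We reduce the count of moduli to a fixed ruled surface. Spread out $(P,R)$, the components of $R$, and their normalisations. In this step and the next, $(P,R)$ denotes a closed fibre. There is at most one irreducible curve of negative self-intersection on $P$, and it is a section \cite[V.2.20, V.2.21]{Ha}. Let $\Sigma$ be this curve if it exists and is a component of $R$, and let $\Sigma=0$ otherwise. Put $\Theta=T_P(-\log\Sigma)$.

The Kuranishi space of the pair $(P,\Sigma)$ has tangent space $H^1(\Theta)$ \cite{Ka}. Map $T$ locally to this space and take the fibre over the origin. It contains a connected manifold $T_0$ with $\dim T_0\ge\dim T-h^1(\Theta)$ over which the family of pairs $(P_t,\Sigma_t)$ is trivial.

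Let $G$ be the identity component of $\Aut(P,\Sigma)$, which has dimension $h^0(\Theta)$. Consider the curves $\alpha(R_t)\subset P$ for $(\alpha,t)\in G\times T_0$. A given curve is the branch divisor of only finitely many double covers, so it arises from only countably many $t$. Its stabiliser in $G$ is finite, because the elements of the identity component of the stabiliser lift to birational automorphisms of a surface of general type. So the map $(\alpha,t)\mapsto\alpha(R_t)$ has countable fibres.

For a component $C$ of $R$ with normalisation $\nu\colon C^\nu\to P$, put $N_C=K_{C^\nu}-\nu^*K_P$. The curve $\Sigma$ does not move. Applying Lemma \ref{l-characteristic} to the other components, at a general point of $G\times T_0$, we obtain
\begin{equation}\label{e-count}
\dim T\le h^1(\Theta)-h^0(\Theta)+\sum_{C\ne\Sigma}h^0(N_C).
\end{equation}

\emph{Step 4.} We evaluate the right hand side of \eqref{e-count}. The restriction of $\Omega_P(\log\Sigma)\otimes\omega_P$ to a fibre is an extension of line bundles of negative degree, so $h^2(\Theta)=0$ by Serre duality. Moreover $\chi(T_P)=6(1-b)$. Therefore
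$$
h^1(\Theta)-h^0(\Theta)=6(b-1)+\chi(N_\Sigma),
$$
where the last term is omitted if $\Sigma=0$.

Let $C\ne\Sigma$ be a component of $R$. If it is a fibre, then $h^1(N_C)=0$. Otherwise $C^2\ge0$ implies $K_{P/B}\cdot C\le0$, hence $K_P\cdot C\le(2b-2)\,C\cdot F$. A line bundle of degree $j$ on a curve has at most $\max\{0,j+1\}$ independent sections, so in both cases
$$
h^1(N_C)=h^0(\nu^*K_P)\le2b\,C\cdot F.
$$
The sum of these terms is at most $2b(2g+2)$. On the other hand $\chi(N_C)=g_C-1-K_P\cdot C$, so \eqref{e-numbers} and \eqref{e-delta} give
$$
\sum_C\chi(N_C)=\frac12R\cdot(R-K_P)-\delta=(2g+3)n-(2g+2)(b-1)-\delta.
$$
Adding up,
\begin{equation}\label{e-moduli}
\dim T\le(2g+3)n-\delta+2g-4+(2g+8)b.
\end{equation}

\emph{Step 5.} Finally we compare \eqref{e-volume} and \eqref{e-moduli}. Let $g\ge3$. We claim that
$$
(2g+3)n-\delta\le\frac52\big(2(g-1)n-\gamma\delta\big).
$$
Both sides are affine functions of $\delta$, so by \eqref{e-range} it is enough to check $\delta=0$ and $\delta=(2g+2)n$. These cases read $(2g+3)n\le5(g-1)n$ and $n\le\frac{5(g-2)}{g+2}n$, and both hold for $g\ge3$. Therefore
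$$
\dim T\le\frac52k+22g-24-(18g-28)b,
$$
which proves (1).

Let $g=2$. Then $2n\le k-8(b-1)+\frac16\delta$ and $\dim T\le7n-\delta+12b$, hence
$$
\dim T\le\frac72k+28-16b-\frac5{12}\delta.
$$
If $\dim T=\frac72k+28$, then $b=0$, $\delta=0$ and $k=2n-8$. In this case $R$ is smooth, so
$$
\chi=2+\frac18R\cdot(R+2K_P)=n-1
$$
and $k=2\chi-6$. This proves (2).
\end{proof}

\section{\bf Proofs of main results}

\begin{proof}[Proof of Theorem \ref{t-gap}]
Take a family over $T$ dominating $\mathcal M$ as in \ref{ss-families}, and apply Proposition \ref{p-trichotomy} to its geometric generic fibre $S$. By assumption $S$ has no fibration of genus two. In case (1) we use $\dim T\le h^1(T_S)$. In case (2), Lemma \ref{l-fibred} gives $\dim T\le2k+52$. In case (3), Proposition \ref{p-hyperelliptic}(1) gives $\dim T\le\frac52k+2374$. For $k\ge50000$ the last two bounds are smaller than $\frac13(10k+112)$.
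\end{proof}

\begin{proof}[Proof of Theorem \ref{t-sharp}]
Let $\mathcal M$ be a component of dimension $M(S)$ through $S$. If its general member has a fibration of genus two, then we apply Proposition \ref{p-hyperelliptic}(2). Otherwise Theorem \ref{t-gap} gives $\dim\mathcal M<\frac72k+28$. This proves the inequality and the statement about equality.

For the last claim we recall Horikawa's construction \cite{Ho}. Let $k\ge50000$ be even and put $n=\frac12k+4$. Let $P\to\PP^1$ be the Hirzebruch surface $\mathbb F_0$ if $n$ is even and $\mathbb F_1$ if $n$ is odd. The class $-3K_{P/\PP^1}+nF$ is very ample and divisible by two, and its linear system has dimension $7n+6$. Let $R$ be a smooth member and $S\to P$ the double cover branched along it. As $K_P+\frac12R$ is very ample, $S$ is minimal of general type with $K_S^2=2n-8=k$, and $S\to P$ is its canonical map. Thus $S$ determines $R$ up to the action of $\Aut(P)$, which has dimension $6$. These surfaces therefore have at least $7n=\frac72k+28$ moduli.
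\end{proof}

\begin{proof}[Proof of Theorem \ref{t-linear}]
The normalisation of the geometric generic fibre is a disjoint union of normal stable pairs $(X_j,B_j)$, where $B_j$ includes the conductor. Their coefficients are in $\Phi\cup\{1\}$, and their volumes $v_j$ add up to $v$. Spread them out and apply Proposition \ref{p-normal} to each of them. We get a morphism $T\to\prod U_j$ with $\sum\dim U_j\le cv$ such that only countably many normalisations occur over each fibre.

A stable pair is determined by its normalisation and an involution of the normalised conductor preserving the different \cite[Chapter 5]{Ko2}. The normalised conductor with its different is an lc pair with ample log canonical divisor, so it has finitely many automorphisms. Hence only countably many stable pairs occur over each fibre of $T\to\prod U_j$. By maximal variation these fibres are countable, and so $\dim T\le cv$.
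\end{proof}

\end{document}
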